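# The transition to chaos in noisy random neural networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sompolinsky, Crisanti and Sommers predicted in 1988 that a large neural network with random asymmetric couplings becomes chaotic when its gain $g$ exceeds $1$. We prove this in the presence of arbitrarily weak noise, with time sent to infinity before the network size. For the discrete-time network we prove the Molgedey–Schuchhardt–Schuster formula for the top Lyapunov exponent, at every gain and every positive noise level.

## 1. Results

Let $J$ be an $N\times N$ matrix with independent $\mathcal N(0,1/N)$ entries, and let $\phi=\tanh$. Functions and products of vectors are taken coordinatewise. For $g,\sigma>0$, consider the network and its linearization

$$dx_t=(-x_t+gJ\phi(x_t))\,dt+\sigma\,dW_t,\qquad \dot v_t=-v_t+gJ(\phi'(x_t)v_t).\tag{1}$$

For each $J$, the diffusion has a unique stationary law $\pi_J$. Write $v_t=M_tv_0$. The top Lyapunov exponent $\lambda_N=\lim_{t\to\infty}t^{-1}\log\|M_t\|$ exists almost surely and depends only on $J$.

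**Theorem 1.** As $N\to\infty$:

(a) For every $g>1$ there are $\sigma_0(g),c(g)>0$ such that $\mathbb P(\lambda_N\ge c(g))\to1$ for every $\sigma\in(0,\sigma_0(g)]$.

(b) For all $g,\sigma,\varepsilon>0$, $\mathbb P(\lambda_N\le g-1+\varepsilon)\to1$.

Thus the weak-noise threshold for chaos is exactly $g=1$. The lower bound does not deteriorate as $\sigma\to0$.

**Theorem 2.** Let $g,\sigma>0$ and $x_{t+1}=gJ\phi(x_t)+\sigma\xi_{t+1}$, where the $\xi_t$ are independent standard Gaussian vectors. The top Lyapunov exponent converges in probability to

$$\lambda_\infty=\tfrac12\log\big(g^2\,\mathbb E\,\phi'(\sqrt qZ)^2\big).$$

Here $Z\sim\mathcal N(0,1)$, and $q$ is the unique solution of $q=\sigma^2+g^2\mathbb E\,\phi(\sqrt qZ)^2$.

We do not treat $\sigma=0$, and we do not identify the limiting exponent in continuous time.

**Previous work.** The threshold $g=1$ was predicted in [1] by dynamical mean-field theory, which was extended to (1) in [2]. The formula in Theorem 2 was predicted in [3]. Recently Clark [4] and Wang and Dai [5] derived the whole Lyapunov spectrum by mean-field methods. Both explicitly assume an exchange of limits.

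The rigorous mean-field theorems for such networks concern bounded time intervals and initial data independent of $J$ [6–9]. They do not determine $\lambda_N$, because the limits in time and size need not commute [10]. For $\lambda_N$ itself I know only elementary bounds, such as $\lambda_N\le 2g-1+o(1)$, and no proof of positivity for any $g$. The results of [12, 13] on noisy standard maps concern a large expansion parameter in fixed dimension.

**Method.** We use the idea of Lian and Stenlund [11]: noise bounds the stationary density whatever the dynamics does, so sets of small volume are rarely visited. In dimension $N$ the bound is only $e^{CN}$. However, it costs $e^{-cRN}$ for $J$ to act atypically in $R$ orthogonal directions generated by the dynamics. The bound therefore forces mean-field behaviour in all but boundedly many directions. A volume argument excludes the remaining "frozen" directions. Independent copies of the noise then show that the tangent vector acquires a Gaussian component growing at the mean-field rate.

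**Notation.** We use the norm $|x|^2=N^{-1}\sum_i x_i^2$. For kernels in two time variables, products are pointwise, and $A\preceq B$ means that $B-A$ is positive semidefinite. Put $\operatorname{Gram}(f)(t,s)=\langle f_t,f_s\rangle$, $D(t,s)=e^{-|t-s|}$, and

$$(Kf)_t=\int_{-\infty}^te^{s-t}f_s\,ds,\qquad \mathcal K=g^2K\otimes K,\qquad \mathcal L_VB=\mathcal K(VB).$$

Functions on a half-line are extended by zero. Sections 2–7 concern (1).

## 2. From the density bound to Gaussian limits

Let $\gamma=\mathcal N(0,\sigma^2I/2)$.

**Lemma 3.** If $\|J\|\le3$, then $\pi_J(A)\le e^{C_1N}\gamma(A)^{1/2}$ for all Borel sets $A$, where $C_1=18g^2/\sigma^2$.

*Proof.* In stationarity $x_t=z_t+b_t$, where $z$ is an Ornstein–Uhlenbeck process with law $\gamma$ and $|b_t|\le3g$. Hence

$$x_1=e^{-1}z_0+\int_0^1e^{s-1}(\sigma\,dW_s+\alpha_s\,ds),\qquad \alpha_s=gJ\phi(x_s)+e^{-s}b_0.$$

Since $|\alpha_s|\le6g$, Girsanov's theorem removes $\alpha$ with a density of second moment at most $e^{2C_1N}$. Apply Cauchy–Schwarz. ∎

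### Programs

Let $\ell=\lfloor\log\log N\rfloor$, and put a grid of mesh $1/\lceil N^{2/3}\rceil$ on $[0,\ell]$. Take independent Brownian motions $W^1,\dots,W^\ell$, and set $z^a_t=\sigma\int_0^te^{s-t}dW^a_s$.

Let $h^a_t\in L^2(\mathbb R_+)^\ell$ be the integrand of $z^a_t$. Let $\mathfrak h_N$ be the span of these integrands at grid times; its dimension is $o(N)$. Define

$$\mathbf J:\mathbb R^N\oplus\mathfrak h_N\to\mathbb R^N,\qquad \mathbf J(f,h)=Jf+\sum_a\int h^a\,dW^a .$$

The images under $\mathbf J$ of an orthonormal basis are independent standard Gaussian vectors.

The *defect* $\operatorname{def}(X)$ is the Wasserstein-2 distance between the empirical law of the coordinates of $\mathbf JX$ and $\mathcal N(0,|X|^2)$. It is homogeneous in $X$, and it is $4$-Lipschitz when $\|\mathbf J\|\le3$.

A *program* successively queries the values of $\mathbf J$ at $\nu=o(N)$ vectors. Each query depends measurably on the earlier answers and on an input. The *query space* is the span of the queries. By adding dummy queries, we may assume its dimension is exactly $\nu$ and that $\nu\to\infty$.

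Orthonormalize the queries, and let $\Gamma$ be the $N\times\nu$ matrix of answers. If the input is independent of $\mathbf J$, then $\Gamma$ has independent standard Gaussian entries. This is the usual Gaussian conditioning argument [14].

**Lemma 4.** Fix $\kappa>0$, and suppose the input is independent of $\mathbf J$. For large $N$, the probability that $\|\Gamma\|\le3$ and the query space contains $R$ orthonormal vectors of defect at least $\kappa$ is at most $e^{-R\kappa^2N/40}$.

*Proof.* The orthonormal $R$-frames in $\mathbb R^\nu$ have a $\kappa/8$-net of size at most $(1+16/\kappa)^{\nu R}=e^{o(N)R}$. On the event in question, some frame of the net has all its defects at least $\kappa/2$. For a fixed frame the defects are independent, have mean $o(1)$, and are $N^{-1/2}$-Lipschitz functions of standard Gaussian vectors. So each is at least $\kappa/2$ with probability at most $e^{-\kappa^2N/32}$. ∎

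Unless stated otherwise, the input consists of $x_0$ and the part of the Brownian motions orthogonal to $\mathfrak h_N$. By first querying a basis of $\mathfrak h_N$, a program learns all the noise. The solutions of (1) satisfy

$$x^a_t=e^{-t}x_0+z_t^a+gJF^a_t,\qquad F^a=K\phi(x^a),$$

$$v_t=e^{-t}v_0+gJU_t,\qquad U=K(\phi'(x)v).$$

Replacing $JF_t$ and $JU_t$ by their values at the last grid time gives a program. By Gronwall's inequality it computes $F^a$ and $x^a$ with error $O(e^{C\ell}N^{-2/3})$. It therefore computes $x^a$ in the supremum norm, and $U$ when $|v_0|=1$, with error $O(e^{C\ell}N^{-1/6})$.

The *main family* consists of the at most $5^N$ programs that compute all the $F^a$, together with $U$ along $x^1$ for one $v_0$ in a fixed $1/2$-net of the unit sphere. A few other families appear below. Each is specified by finitely many rational parameters and does not depend on $J$. We fix this countable list of families in advance.

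### Good samples

Sample $J$, then $x_0\sim\pi_J$, and then the Brownian motions. Put $b_0=2C_1+2$, and let $B_\delta$ be the ball of radius $\delta$. Consider the following conditions, with $\kappa,\delta$ rational.

**(G1)** $\|\mathbf J\|\le3$ and $|x_0|\le C$. Each $z^a$ oscillates by at most $N^{-1/6}$ on each grid interval. Also $\|J^k\|\le k+2$ for each $k$.

**(G2)** If a listed family has at most $e^{bN}$ programs and $R\kappa^2/40>b+b_0$, then none of its query spaces contains $R$ orthonormal vectors of defect at least $\kappa$. For families that use only $J$, this holds with $0$ in place of $b_0$.

**(G3)** Take a listed program that has input $\xi\in\mathbb R^N$ and queries only $J$. Consider those $\xi$ whose query space contains both a unit vector of defect at least $\kappa$ and a vector $f$ with $|f|\le2g$ and $|\xi-Jf|\le\delta$. These $\xi$ have volume at most $e^{-\kappa^2N/50}\operatorname{vol}B_\delta$.

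The bound on $J^k$ follows from the theorem of Bai and Yin that $\limsup_N\|J^k\|\le k+1$ almost surely [15]. The rest of (G1) consists of standard Gaussian estimates.

If $x_0$ had law $\gamma$ independently of $J$, each instance of (G2) would fail with probability at most $e^{-b_0N}$, by Lemma 4. Lemma 3 turns this into $e^{-N}$ under the true law. For families that use only $J$, Lemma 4 suffices.

For (G3), note that the law of $\Gamma$ does not depend on $\xi$. Given $\Gamma$ with $\|\Gamma\|\le3$, the admissible $\xi$ lie within $\delta$ of a bounded subset of an $o(N)$-dimensional space. This neighbourhood has volume at most $e^{o(N)}\operatorname{vol}B_\delta$. Fubini's theorem, Lemma 4 and Markov's inequality give (G3) with probability tending to one.

At size $N$ we impose the first $j_N$ of these countably many conditions, where $j_N\to\infty$ slowly. A sample satisfying them is *good*. The conditions on $J$ alone hold with probability tending to one, and the others fail with probability at most $e^{-4cN}$.

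Call $J$ *good* if it satisfies the former conditions and the latter fail with conditional probability at most $e^{-2cN}$. Then $\mathbb P(J\text{ is good})\to1$. Given a good $J$, call $x_0$ *good* if the conditional failure probability is at most $e^{-cN}$. The remaining $x_0$ have $\pi_J$-measure at most $e^{-cN}$. Since $N^{-10\ell}\gg e^{-cN}$, we obtain:

**Selection principle.** If $J$ and $x_0$ are good and $\mathcal B$ is a set of Brownian paths of probability at least $N^{-10}$, then some good sample has $W^1,\dots,W^\ell\in\mathcal B$. The set $\mathcal B$ may depend on $J$ and $x_0$.

### The limit space

We will argue by contradiction along a sequence of good samples with $N\to\infty$. Fix a nonprincipal ultrafilter on this sequence; "most $N$" refers to it. Let $\mathcal H$ and $\mathcal H'$ be the Hilbert ultraproducts of $\mathbb R^N$ and $\mathbb R^N\oplus\mathfrak h_N$, that is, bounded sequences modulo null sequences. When forming their elements we round times down to the grid.

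Let $(\Omega,\mu)$ be the Loeb space of the uniform measures on $\{1,\dots,N\}$ [16]. The closure in $\mathcal H$ of the sequences with uniformly bounded coordinates is $L^2(\mu)$. Its orthogonal complement consists of the *sparse* vectors, which can be represented on $\varepsilon N$ coordinates for every $\varepsilon>0$. Bounded diagonal matrices preserve both subspaces.

The $L^2$ part of a vector is its coordinatewise limit, and its law is the weak limit of the empirical laws. Bounded Lipschitz functions of a vector depend only on this part. If $\operatorname{def}(X)=0$, then $\mathbf JX$ belongs to $L^2(\mu)$ and has law $\mathcal N(0,|X|^2)$.

Call a bounded sequence in $\mathcal H'$ *cheap* if for each $\eta>0$ there is a function $b(R)=o(R)$ with the following property. For most $N$, any $R$ given terms lie within $\eta$ of a single query space from a listed family of size at most $e^{b(R)N}$. A sequence of processes is cheap if each finite linear combination of its values is cheap.

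**Lemma 5.** Suppose $(X^n_t)$ is cheap, $X^n_t\rightharpoonup X_t$, and $\operatorname{Gram}(X^n-X)\to\rho$. Then the sparse part of $y^n_t=\mathbf J(X^n_t-X_t)$ tends to zero. Jointly with any fixed measurable functions on $\Omega$, the process $y^n$ converges in finite-dimensional law to an independent centred Gaussian process $y$ of covariance $\rho$. Its second moments also converge.

We write $y^n\Rightarrow y$. In particular, $\psi(u,y^n)\rightharpoonup\mathbb E_y\psi(u,y)$ for fixed $u$ and bounded continuous $\psi$.

*Proof.* By Cramér–Wold it suffices to treat one sequence $Y^n=X^n-X$ with $|Y^n|^2\to\rho>0$. By Mazur's lemma, $X$ is a norm limit of convex combinations of the $X^n$. Hence $(Y^n)$ is cheap.

Suppose $\operatorname{def}(Y^n/|Y^n|)\ge2\kappa$ infinitely often. Since $Y^n\rightharpoonup0$, we can choose $R$ of these normalized terms within $\eta$ of an orthonormal system $(e_j)$. The $e_j$ lie within $C\eta$ of one query space. Using principal angles, that space contains an orthonormal system $(e'_j)$ with $\sum_j|e_j-e_j'|^2\le CR\eta^2$. For small $\eta$, at least half of the $e_j'$ have defect at least $\kappa$. For large $R$ this contradicts (G2).

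Thus $\operatorname{def}(Y^n)\to0$, which proves everything except independence. The same argument applies to $Y^n-Y^m$ with $m\gg n\to\infty$. Any weak limit $\chi$ of $e^{iy^n}$ therefore satisfies

$$\int\chi\,d\mu=e^{-\rho/2},\qquad \|\chi\|^2=\lim_n\lim_m\int e^{i(y^n-y^m)}d\mu=e^{-\rho}.$$

So $\chi$ is constant. Applying this to all multiples of $y^n$ gives independence. ∎

**Lemma 6.** If $b$ is sparse, then $|Jb|=|b|$, and $J^kb\in L^2(\mu)$ for all $k\ge1$.

*Proof.* The unit vectors supported on $\varepsilon N$ coordinates have an $\eta$-net of size $e^{\beta N}$, where $\beta\to0$ as $\varepsilon\to0$. For each net point $b'$, query $b',Jb',\dots,J^{k-1}b'$. Condition (G2) with $R=1$ gives $\operatorname{def}(J^{k-1}b)=0$. ∎

## 3. A linear stability lemma

Let $d_t$ be a continuous path in the unit ball of a Hilbert space, and suppose $V=\operatorname{Gram}(d)\ge0$ pointwise. Then $\mathcal L_V$ preserves both $\preceq$ and the pointwise order. For $t\ge s$, define the iterated integrals

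$$P_n(t,s)=g^ne^{s-t}\int_{t>t_1>\dots>t_n>s}d_{t_1}\otimes\dots\otimes d_{t_n}.$$

They satisfy $\|P_n(t,t-r)\|\le e^{-r}(gr)^n/n!$. Since $\mathcal L_V\operatorname{Gram}(b)=\operatorname{Gram}(gK(d\otimes b))$, we have

$$\mathcal L_V^n1(t,t)=\Big\|\int_{-\infty}^t P_n(t,s)\,ds\Big\|^2,\qquad \mathcal L_V^nD(t,t)=2\int_{-\infty}^t\|P_n(t,s)\|^2ds.\tag{2}$$

The series $P=\sum_nP_n$ solves $\partial_tP=-P+gd_t\otimes P$. It satisfies Chen's identity $P(t,r)=P(t,s)\otimes P(s,r)$. Hence $\|P\|_1=\sum_n\|P_n\|$ is submultiplicative.

The next lemma is in the spirit of Datko's stability theorem.

**Lemma 7.** Suppose $\sum_n\mathcal L_V^nD(t,t)\le A$ for all $t\in\mathbb R$. There are $M\ge1$, $c_0>0$ and $\vartheta<1$, depending only on $A$ and $g$, such that:

(i) $|\mathcal L_V^nB|\le M\vartheta^n\sup|B|$. In particular, every bounded covariance $\rho$ with $\rho\preceq\mathcal L_V\rho$ vanishes.

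(ii) If $\|\tilde d-d\|\le c_0/(gM)$ on $[s,t]$, then the series built from $\tilde d$ satisfies $\|\tilde P(t,s)\|_1\le Me^{-c_0(t-s)}$.

*Proof.* The terms with $n>2egr$ contribute at most $e^{-r}$ to $\|P(t,t-r)\|_1$. Cauchy–Schwarz on the other terms and (2) give

$$\int_1^\infty\|P(t,t-r)\|_1^2\,\frac{dr}r\le C(A,g).$$

So for each $t$ there is an $r$ in a fixed interval $[1,T]$ with $\|P(t,t-r)\|_1\le\frac12$. Submultiplicativity gives $\|P(t,s)\|_1\le Me^{-2c_0(t-s)}$. Duhamel's formula and Gronwall's inequality give (ii).

For (i), use the first identity in (2). Bound $\|P_n(t,t-r)\|$ by $2^{-n}e^{-r}$ when $r<n/(2eg)$, and by $Me^{-2c_0r}$ otherwise. Then enlarge $M$. ∎

We also use the following inequalities. If $Y$ is a centred Gaussian process with covariance $S$, then

$$S\cdot\mathbb Ef_t'(Y_t)\,\mathbb Ef_s'(Y_s)\ \preceq\ \operatorname{Cov}(f_t(Y_t),f_s(Y_s))\ \preceq\ S\cdot\mathbb E[f_t'(Y_t)f_s'(Y_s)].\tag{3}$$

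The first follows by projecting $\sum c_tf_t(Y_t)$ onto linear functions of $Y$. The second is the Gaussian Poincaré inequality.

## 4. There are no frozen states

A *mean-field solution* is a bounded continuous covariance $S$ on $\mathbb R^2$ such that

$$S=\tfrac{\sigma^2}2D+\mathcal K\big[\mathbb E\,\phi(Y_t)\phi(Y_s)\big],\tag{4}$$

where $Y$ is centred Gaussian with covariance $S$. We assume neither stationarity nor uniqueness.

Let $\mathcal E\subset\mathcal H'$ be an ultraproduct of query spaces from the main family. It is a closed subspace, and every bounded sequence in it is cheap.

A *sequence of windows* consists of integers $a_n$ and grid times $t_n=t_n(N)$ with $\lim_N(\ell-t_n)=\infty$. We require that $\lim_Nt_n$ and $\lim_N|t_n-t_m|$ tend to infinity as $n\to\infty$, for each fixed $m$. Put

$$x^n_t=x^{a_n}_{t_n+t},\qquad X^n_t=(gF^{a_n}_{t_n+t},\,h^{a_n}_{t_n+t})\in\mathcal E.$$

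**Proposition 8.** Suppose $J$, $x_0$ and the sample are good. Along a subsequence of any sequence of windows, $X^n_t\rightharpoonup0$ for all $t$, and $x^n\Rightarrow Y$, where the covariance of $Y$ is a mean-field solution.

*Proof.* Put $\phi_\theta(x)=\mathbb E\phi(x+\sqrt\theta Z)$ and $S_t=S(t,t)$. Both $\phi_\theta$ and $\phi_\theta'$ are Lipschitz in $(x,\theta)$.

Let $\Lambda$ be the set of pairs $(F,S)$, with $F:\mathbb R\to\mathcal E\cap\mathcal H$ and $S$ a covariance, that satisfy

$$u=gJF,\qquad m_t=\phi_{S_t}(u_t),\qquad F=Km,$$

$$S=\tfrac{\sigma^2}2D+\mathcal K\int\operatorname{Cov}_Y\big(\phi(u_t+Y_t),\phi(u_s+Y_s)\big)\,d\mu .$$

Here $Y$ is centred Gaussian with covariance $S$. These are analogues of the equations of [17]. Their solutions are uniformly bounded and uniformly Lipschitz, and $S_t\ge\sigma^2/2$.

The noise components of $X^n_t$ are weakly null, and their Gram kernel tends to $\sigma^2D/2$. Pass to a subsequence with $X_t^n\rightharpoonup(gF_t,0)$ and convergent Gram kernels. Lemma 5 gives $x^n-u\Rightarrow Y$, and hence $\phi(x_t^n)\rightharpoonup m_t$. Computing the Gram kernel of $X^n-(gF,0)$ shows that $(F,S)\in\Lambda$. So it suffices to prove that $u=0$, and hence $F=0$, throughout $\Lambda$.

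For $(F,S)\in\Lambda$, let $d_t=\phi'_{S_t}(u_t)$ and $V=\operatorname{Gram}(d)$. By (3), $S\succeq\frac{\sigma^2}2D+\mathcal L_VS$. Iterating gives

$$\sum_n\mathcal L_V^nD(t,t)\le1+2g^2/\sigma^2.\tag{5}$$

Thus Lemma 7 applies uniformly on $\Lambda$.

**Step 1: $\Lambda$ is compact under locally uniform norm convergence.** Given a sequence in $\Lambda$, pass to a subsequence with $S^n\to S$, $F^n\rightharpoonup F$ and $g^2\operatorname{Gram}(F^n-F)\to\rho$. By Lemma 5, $u^n-u\Rightarrow r$, where $r$ has covariance $\rho$. Therefore

$$\rho=\mathcal K\int\operatorname{Cov}_r\big(\phi_{S_t}(u_t+r_t),\phi_{S_s}(u_s+r_s)\big)d\mu\preceq\mathcal L_{V^\infty}\rho,$$

where $V^\infty=\lim V^n$ and we used (3). The bound (5) passes to $V^\infty$. So $\rho=0$, the convergence is strong, and the limit lies in $\Lambda$.

**Step 2: random perturbations decay.** Fix $(F,S)\in\Lambda$ and an interval $[t_-,t_+]$. At finite $N$, represent $u$ on this interval by a solution of $\dot u=-u+gJ\phi_{S_t}(u)$. For a standard Gaussian vector $Z$, put $\xi=u_{t_-}+\delta Z$ and solve

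$$\tilde u_t=e^{t_--t}\xi+gJ\tilde F_t,\qquad \tilde F_t=\int_{t_-}^te^{s-t}\phi_{\theta(s)}(\tilde u_s)\,ds,\tag{6}$$

with $\theta(t)=(S_t-|\tilde u_t-u_t|^2)_+$. The reduced smoothing compensates for the variance of the perturbation. We claim that if $\delta$ is small in terms of $g$ and $\sigma$ alone, then for most $N$

$$\mathbb P_Z\big(|\tilde u_t-u_t|\le2M\delta e^{-c_0(t-t_-)}\text{ on }[t_-,t_+]\big)\ge\tfrac12.\tag{7}$$

Suppose not. Use the selection principle to choose new noises such that every $Z^a=z^a_1/|h^a_1|$ violates the inequality. The functions $\theta^a$ are uniformly Lipschitz, so along a subsequence they converge to some $\theta$.

The sequence $(\tilde F^a,h^a_1)$ is cheap. Indeed, a program can approximate any $R$ of the solutions (6) using rational step functions in place of the $\theta^a$ and a single net point in place of $u_{t_-}$. The size of the net does not depend on $R$.

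By Lemma 5, along a further subsequence $\tilde u^a\rightharpoonup\bar u$ and $\tilde u^a-\bar u\Rightarrow r$. Let $\rho$ be the covariance of $r$. Then

$$\dot{\bar u}=-\bar u+gJ\phi_{\theta+\rho_t}(\bar u),\qquad \bar u_{t_-}=u_{t_-},\qquad\theta=(S_t-\rho_t-|\bar u_t-u_t|^2)_+ .$$

Take $2M\delta\le\sigma/\sqrt2$, and work up to the first time at which $\sqrt{\rho_t}=2M\delta$. Until then $|\theta+\rho_t-S_t|\le|\bar u_t-u_t|^2$, so Gronwall's inequality gives $\bar u=u$.

Put $\tilde d_t=\phi'_{\theta(t)}(u_t+r_t)$. Its $L^2$ distance from $d_t$ is at most $CM\delta$. By (3),

$$\rho\preceq\delta^2e^{2t_--t-s}+\mathcal L_{\operatorname{Gram}(\tilde d)}\,\rho .$$

Iterating and applying Lemma 7(ii) gives $\sqrt{\rho_t}\le\delta\|\tilde P(t,t_-)\|_1\le M\delta e^{-c_0(t-t_-)}$. So this bound holds on the whole interval. Since $|\tilde u^a_t-u_t|\to\sqrt{\rho_t}$ uniformly, this contradicts the choice of the $Z^a$ and proves (7).

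**Step 3: almost closed orbits vanish.** Suppose $|u_{t_+}-u_{t_-}|\to0$ along sequences $t_\pm\to\pm\infty$. We show that every finite combination $f=\sum c_jF_{s_j}$ has zero defect. The argument is a volume version of the Kac–Rice first moment method.

Suppose instead that $|f|=1$ and $\operatorname{def}(f)>2\kappa$. Fix $\delta$ as in Step 2, and fix $0<\beta<\kappa^2/50$. Consider the points $\xi$ for which $|Z|=1+o(1)$ and the event in (7) holds. On this shell the Gaussian density of $\xi$ is $e^{o(N)}/\operatorname{vol}B_\delta$. So these points have volume at least $e^{-o(N)}\operatorname{vol}B_\delta$.

Take $t_\pm$ far along the sequences. By (7), $\sum c_j\tilde F_{s_j}$ is then as close to $f$ as we wish. Moreover,

$$|\xi-gJ\tilde F_{t_+}|\le\delta|Z|+|u_{t_-}-u_{t_+}|+|u_{t_+}-\tilde u_{t_+}|+e^{t_--t_+}|\xi|\le\delta(1+\beta/2).$$

A finite set of rational step functions, independent of $N$, approximates all possible $\theta$ to any given accuracy. Each step function turns (6) into a program with input $\xi$. By (G3), our points have volume at most $Ce^{-\kappa^2N/50}(1+\beta)^N\operatorname{vol}B_\delta$. This is a contradiction.

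Hence $u$ is a centred Gaussian process on $(\Omega,\mu)$, with covariance $\rho=\mathcal K\operatorname{Gram}(m)$. Since $\phi$ is odd, $m_t$ has mean zero. So (3) gives $\rho\preceq\mathcal L_V\rho$, and Lemma 7 gives $u=0$.

**Step 4: all orbits vanish.** Time shifts act continuously on the compact metric space $\Lambda$. Points of minimal sets are recurrent in both time directions, so they have $u=0$ by Step 3. The forward and backward limit sets of any orbit contain minimal sets. Hence every orbit satisfies $\liminf_{t\to\pm\infty}|u_t|=0$, and Step 3 applies to it too. ∎

## 5. Mean-field solutions are unstable

**Proposition 9.** For $g>1$ there are $\sigma_0,T_0>0$ and an integer $n_0\ge1$ with the following property. Let $0<\sigma\le\sigma_0$, let $S$ solve (4), and put $d_t=\phi'(Y_t)$. Then for every $t$ there is $r\le T_0$ with $\|P_{n_0}(t,t-r)\|\ge3$.

*Proof.* Assume $\sigma\le1$. The logistic law is a scale mixture of centred Gaussians [18]. Thus $\phi(x)=\mathbb E\operatorname{sign}(x+\sqrt\alpha Z)$ for some random $\alpha>0$.

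Let $\alpha'$ be an independent copy of $\alpha$, and put $\beta=((S_t+\alpha)(S_s+\alpha'))^{-1/2}$. Write $p_t=\mathbb E\phi'(Y_t)$, $V=\operatorname{Gram}(d)$ and $\mathbb E\phi(Y_t)\phi(Y_s)=HS$. The arcsine formula gives

$$p_tp_s=\tfrac2\pi\mathbb E\beta,\qquad H=\tfrac2\pi\mathbb E\,\beta\frac{\arcsin(\beta S)}{\beta S},\qquad V=\tfrac2\pi\mathbb E\frac{\beta}{\sqrt{1-\beta^2S^2}}.$$

The inequality $\theta^2\le\sin\theta\tan\theta$ and Cauchy–Schwarz yield

$$p_tp_s\le H,\qquad H^2\le p_tp_sV\le1.\tag{8}$$

The power series of arcsine shows that $H$ is positive semidefinite. Since $S=\frac{\sigma^2}2D+\mathcal L_HS$, Lemma 7 applies to $H$. It gives $S=\frac{\sigma^2}2\sum_n\mathcal L_H^nD$, so $S\ge0$ pointwise.

*The variance is bounded below uniformly in $\sigma$.* For $t,s\ge r$, positivity gives

$$S(t,s)\ge e^{2r-t-s}S_r+g^2\int_r^t\!\!\int_r^se^{t'+s'-t-s}p_{t'}p_{s'}S(t',s')\,ds'dt'.\tag{9}$$

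Put $g_1=(1+g)/2$. Choose $q_1>0$ such that $S_t\le q_1$ implies $gp_t\ge g_1$. Since $g_1>1$, we can choose $L$ with $e^{-2L}\sum_n(g_1L)^{2n}/n!^2>2$.

Let $q_*=\inf_tS_t>0$, and pick $t$ with $S_t<2q_*$. By (9), $S_r\le2e^{2L}q_*$ on $[t-L,t]$. If this bound were at most $q_1$, iterating (9) would give $S_t>2S_{t-L}\ge2q_*$. Hence $q_*>q_1e^{-2L}/2$. Also, (9) gives $S\ge q_*D$.

*Instability.* From now on constants depend only on $g$. The cubic term of arcsine gives $(H-p\otimes p)S\ge cD^3$. Direct integration gives $\mathcal K(D^3)\ge cD$. So, pointwise,

$$S\ge\mathcal L_HS\ge c_1D+\mathcal L_{p\otimes p}S .$$

This has two consequences. First, Lemma 7 applies to $p\otimes p$ uniformly in $\sigma$, so $\mathcal L_{p\otimes p}^n1\le M\vartheta^n$. Second, $S\le(1+\varepsilon)\mathcal L_HS$ with $\varepsilon=\sigma^2/(2c_1)$. Iterating, and using (8) with Cauchy–Schwarz,

$$q_*\le C(1+\varepsilon)^n\mathcal L_H^n1(t,t)\le C(1+\varepsilon)^n\big(M\vartheta^n\,\mathcal L_V^n1(t,t)\big)^{1/2}.$$

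Choose $\sigma_0$ so that $1+\varepsilon\le\vartheta^{-1/4}$. By (2),

$$\int_0^\infty\|P_n(t,t-r)\|\,dr\ge c\,\vartheta^{-n/4}.$$

The integrand is at most $(2g)^ne^{-r/2}$, so the range $r>2n\log(2g)$ contributes at most $2$. Take $n_0$ large and $T_0=2n_0\log(2g)$. ∎

## 6. Proof of Theorem 1(a)

Put $\lambda_*=(\log2)/T_0$, $c(g)=\lambda_*/2$ and $\lambda'=3\lambda_*/4$. Suppose that $\lambda_N\le c(g)$ along a sequence of good matrices.

**Step 1: choosing slow trajectories.** The process $(x_t,v_t/|v_t|)$ is Feller and tight, so it has a two-sided stationary version. Put

$$A_{s,t}=\int_s^t\phi'(x_r)\,dr,\qquad \Theta_k=|A_{k,k+1}v_k|.$$

We use $\Theta_k$ rather than $|v_k|$ because $v_k$ might be concentrated on saturated neurons.

Since $\phi'(x)\ge e^{-2|x|}$, we have $0\le\log(|v_k|/\Theta_k)\le2\max_{[k,k+1]}\|x\|_\infty$. In particular, $\Theta_k\ge2^{-N}|v_k|$ except with exponentially small probability. The stationary sequence $\eta_k=\log(\Theta_{k+1}/\Theta_k)-\lambda'$ satisfies $\mathbb E\eta_0^2\le CN$ and $\mathbb E\eta_0\le-\lambda_*/4$. Its partial sums tend to $-\infty$.

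Let $I_k=\sup_{j\ge k}\sum_{k\le i<j}\eta_i$ and $G_k=\{I_k=0\}$. From $I_0=(\eta_0+I_1)_+$ we get

$$\eta_0\le I_0-I_1\le\eta_0+|\eta_0|1_{G_0}.$$

The middle term is integrable, so it has mean zero by stationarity. Cauchy–Schwarz gives $\mathbb P(G_0)\ge c/N$.

Put $L=2e^{1+3g}$ and $G_k'=G_k\cap\{\Theta_{k-1}\le L\Theta_k\}$. Then $G_k\setminus G_k'\subset G_{k-1}$. If $G_0$ holds and $G'_0,\dots,G'_{1-N}$ all fail, then

$$L^N\Theta_0<\Theta_{-N}\le e^{(1+3g)N}|v_0|,$$

which is exponentially unlikely. Hence $\mathbb P(G_1')\ge c/N^2$.

Fix one of the $O(N)$ relevant dyadic ranges of $\Theta_1/|v_0|$, condition on time $0$, and rescale $v_0$. The selection principle gives a good $x_0$, a vector $v_0$, and a good sample in which every copy $a$ satisfies

$$\Theta^a_1\ge1,\qquad \Theta_k^a\le2Le^{\lambda'k}\quad(k\ge0).\tag{10}$$

All copies start from $(x_0,v_0)$. The norm of $v_0$ need not be bounded in $N$.

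**Step 2: the limit along the copies.** Put $\Delta_t=e^tU_t$. Then

$$\Delta_t-\Delta_s=e^sA_{s,t}v_s+g\int_s^t\phi'(x_r)\,J(\Delta_r-\Delta_s)\,dr.\tag{11}$$

Since $A_{s,t}$ increases with $t$, Gronwall's inequality gives

$$\sup_{r\in[s,t]}|\Delta_r-\Delta_s|\le C_t|A_{s,t}v_s|.\tag{12}$$

By (10)–(12), $\Delta^a_t$ and $A^a_{0,t}v_0$ are bounded on bounded time intervals, uniformly in $a$ and $N$. Since $A^a_{0,1}>0$ almost everywhere on $\Omega$, the vector $v_0$ defines an almost everywhere finite function there.

Put $\omega^a(t)=|A^a_{0,t}v_0|^2$. Then $|A^a_{s,t}v_0|^2\le\omega^a(t)-\omega^a(s)$, and $\Delta^a_t-A^a_{0,t}v_0$ is locally Lipschitz. So Riemann sums for $\Delta^a$ converge uniformly in $a$ and $N$. By Helly's theorem, we can pass to a subsequence along which $F^a_t\rightharpoonup\bar F_t$, $U^a_t\rightharpoonup\bar U_t$, and all inner products converge. The limits are continuous outside a countable set of *jump times*.

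The sequence $(F^a,U^a,h^a)$ is cheap. To see this, fix $R$ copies and a time $T$. Let $\bar A=\max_aA^a_{0,T}$ coordinatewise, so that $|\bar Av_0|\le C_T\sqrt R$. Write

$$A^a_{0,t}v_0=(A^a_{0,t}/\bar A)\,\bar Av_0.$$

The multipliers lie in $[0,1]$. Since $\log\phi'$ is Lipschitz, a program computes them to within $o(1)$ in the supremum norm. Given a net point close to $\bar Av_0$, it can therefore solve (11), with $s=0$, for all $R$ copies. The net has size $e^{O(\log R)N}$.

Lemma 5 now gives a limit model on the product of $\Omega$ with a Gaussian space:

$$x_t=u_t+z_t+y_t,\qquad v_t=\bar v_t+w_t.$$

Here $u$ and $\bar v$ are the functions on $\Omega$ given by $e^{-t}x_0+gJ\bar F_t$ and $e^{-t}v_0+gJ\bar U_t$. The jointly Gaussian processes $y$ and $w$ are the limits of $gJ(F^a-\bar F)$ and $gJ(U^a-\bar U)$. Finally, $z_t=\sigma\int_0^te^{s-t}dB_s$, where $B$ is a Brownian motion independent of $(\Omega,y,w)$.

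By Riemann approximation, the coordinates of $(F^a,U^a)$ converge jointly in law to $F=K\phi(x)$ and $U=K(\phi'(x)v)$. By Fatou's lemma, $U_t$ is square integrable.

Let $w^\perp$ be $w$ minus its projection onto the closed span of $y$. Let $Q$ be its covariance, and put $V=\operatorname{Gram}(\phi'(x))$. Let $\Pi$ be the projection onto the orthogonal complement of $L^2(\mu)+\operatorname{span}\{F_s\}$.

For finite combinations $w_c=\sum c_tw_t$ and $y_b=\sum b_sy_s$, Fatou's lemma gives

$$\mathbb E(w_c-y_b)^2=g^2\lim_a|U^a_c-\bar U_c-F^a_b+\bar F_b|^2\ge g^2\|\Pi U_c\|^2.$$

Now $U$ is the sum of a process measurable with respect to $(\Omega,z,y)$ and the process $K(\phi'(x)w^\perp)$. The latter has conditional mean zero, since $w^\perp$ is independent of $(\Omega,z,y)$. Minimizing over $b$ therefore gives

$$Q\succeq g^2\operatorname{Gram}(\Pi U)\succeq\mathcal L_VQ.\tag{13}$$

**Step 3: $Q(t,t)>0$ at some non-jump time $t>0$.** Suppose not. Then $\Pi U_t=0$ at all such times.

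For a Lipschitz function $\chi$ with compact support in $(0,\infty)$, let $\partial_\chi$ be the derivative along the Cameron–Martin shift $z\mapsto z+\varepsilon\chi$. Let $\partial_\chi^*$ be its adjoint. Then $\partial_\chi x_s=\chi(s)$ and $\partial_\chi v_s=0$.

Fix $L'>0$, and let $\Omega'\subset\Omega$ be the set where the function $v_0$ has absolute value at most $L'$. Consider test variables $\zeta'\exp(\int k\,dB)$, where $k$ is bounded with compact support, and $\zeta'$ is a bounded function of $(\Omega,y,w)$ vanishing outside $\Omega'$. Their span is dense among the square integrable variables vanishing outside $\Omega'$.

For two test variables $\zeta_1,\zeta_2$, put $\alpha_i(s)=\mathbb E[\zeta_i\phi'(x_s)]$. Integrating out $B$ shows that $\alpha_i$ is Lipschitz, because $u+y$ is Lipschitz in $L^2$. Set

$$\zeta=\partial^*_{\chi\alpha_2}\zeta_1-\partial^*_{\chi\alpha_1}\zeta_2.$$

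This variable is orthogonal to $L^2(\mu)$. Also $\mathbb E[\zeta\phi(x_s)]=\chi(\alpha_2\alpha_1-\alpha_1\alpha_2)(s)=0$ for all $s$. So $\zeta$ is orthogonal to $U$. Differentiating in time, we get at every non-jump time

$$0=\mathbb E[\zeta\phi'(x_s)v_s]=\chi(s)\big(\alpha_2(s)\mathbb E[\zeta_1\phi''(x_s)v_s]-\alpha_1(s)\mathbb E[\zeta_2\phi''(x_s)v_s]\big).$$

By density, $\phi''(x_s)v_s$ is a constant multiple of $\phi'(x_s)$ on $\Omega'$. Since $\phi''=-2\phi\phi'$, the product $\phi(x_s)v_s$ is constant there. Given $(\Omega,y,w)$, however, $v_s$ is fixed and $x_s$ has a density. Letting $L'\to\infty$, we conclude that $v_s=0$ almost surely.

Consequently, at positive non-jump times:

- $U=0$, so $\bar\Delta_t=e^t\bar U_t$ is sparse;
- $w=0$, so $\Delta^a_t\to\bar\Delta_t$ in norm;
- $\bar v=0$, so $J(\bar\Delta_t-\bar\Delta_s)$ has zero $L^2$ part.

Lemma 6 gives $\bar\Delta_t=\bar\Delta_s$. Choose non-jump times $0<s<1$ and $t>2$. Equation (11) gives $A^a_{s,t}v^a_s\to0$, and then (12) gives $\Delta^a_1-\Delta^a_s\to0$. Since $ev_1=e^sv_s+gJ(\Delta_1-\Delta_s)$, we get $\Theta_1^a\to0$. This contradicts (10).

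**Step 4: growth.** Take a non-jump time $s_0>0$ with $Q(s_0,s_0)>0$. Then $Q\succeq\beta\otimes\beta$, where $\beta=Q(\cdot,s_0)/\sqrt{Q(s_0,s_0)}$ is positive near $s_0$.

Choose a test variable $\zeta$ such that $\alpha(s)=\mathbb E[\zeta\phi''(x_s)]$ is positive near $s_0$. Let $\chi\ge0$ be a bump function supported where $\alpha,\beta>0$. Testing $\phi'(x_s)$ against $\partial_\chi^*\zeta$ shows that $V\succeq c\,(\chi\alpha)\otimes(\chi\alpha)$.

By (13) and the Schur product theorem, $Q\succeq c\,\mathcal L_V^n(\psi\otimes\psi)$ for every $n$, where $\psi=K(\chi\alpha\beta)\ge0$. Beyond the support of $\chi$, the function $\psi$ is a positive multiple of $e^{-t}$. So, with $d=\phi'(x)$ and $s$ beyond that support,

$$Q(t,t)\ge c\,e^{-2s}\|P_n(t,s)\|^2\quad\text{for all }n\text{ and }t\ge s.\tag{14}$$

For every large $t$ there is $r\le T_0$ with $\|P_{n_0}(t,t-r)\|\ge2$. Otherwise take violating times $t_j\to\infty$, and copies $a_j$ whose kernels $\operatorname{Gram}(\phi'(x^{a_j}))$ are within $1/j$ of $V$ on $[0,t_j]^2$. These windows contradict Propositions 8 and 9.

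Since $V\ge0$, restricting the domain of integration gives

$$\|P_{m+n}(t,r)\|\ge\|P_m(t,s)\|\,\|P_n(s,r)\|.$$

Chain such intervals backwards from $t$ until a fixed bounded interval is reached. Then (14) gives $Q(t,t)\ge ce^{2\lambda_*t}$ for large $t$.

Finally, $\mathbb E\phi'(x_s)\ge e^{-2\mathbb E|x_s|}\ge c$. By Fatou's lemma and the independence of $w^\perp$,

$$\liminf_a(\Theta^a_k)^2\ge Q(k,k)\,\mathbb EA_{k,k+1}^2\ge ce^{2\lambda_*k}.$$

This contradicts (10), since $\lambda'<\lambda_*$. ∎

## 7. Proof of Theorem 1(b)

Suppose $\lambda_N\ge\lambda'+2\varepsilon$ along good matrices, where $\lambda'>g-1$. By subadditivity, $\mathbb E\log\|M_\ell\|\ge\ell\lambda_N$. Also $\log\|M_\ell\|\le3g\ell$. Hence $\|M_\ell\|\ge e^{(\lambda'+\varepsilon)\ell}$ with probability bounded below.

Select a good $x_0$, a good sample and a net point $v_0$ with $|v_\ell|\ge\frac12e^{(\lambda'+\varepsilon)\ell}$. Use this $v_0$ in the definition of $\mathcal E$.

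Let $t_n$ be the first grid time at which $\log|v_t|-\lambda't\ge n$. These times form a sequence of windows. For $t\le0$, put

$$v^n_t=v_{t_n+t}/|v_{t_n}|,\qquad U^n_t=U_{t_n+t}/|v_{t_n}|\in\mathcal E.$$

Then $v^n_t=gJU^n_t+o(1)$, and

$$|v_0^n|=1,\qquad|v^n_t|\le e^{\lambda't},\qquad |U^n_t|\le e^{\lambda't}/(1+\lambda').\tag{15}$$

Pass to weak limits $\bar U$ and $\bar v=gJ\bar U$. By Lemma 5 and Proposition 8, $(x^n,v^n-\bar v)\Rightarrow(Y,w)$ along a subsequence, where the limit is jointly centred Gaussian. Since $\phi'$ is even,

$$\phi'(x^n_t)(v^n_t-\bar v_t)\rightharpoonup\mathbb E[\phi'(Y_t)w_t]=0.$$

On the $L^2$ part of $\bar v_t$, multiplication by $\phi'(x^n_t)$ converges weakly to multiplication by $p_t=\mathbb E\phi'(Y_t)$. On the sparse part, $\phi'(x^n_t)-p_t$ acts as a diagonal matrix of norm at most one. Passing to the limit in the integrated equation gives

$$\dot{\bar U}_t=-\bar U_t+p_t\bar v_t+b_t,$$

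where $b_t$ is sparse and its norm is at most that of the sparse part of $\bar v_t$.

By (G1), $\|e^{rJ}\|\le(r+2)e^r$ on $\mathcal H$ for $r\ge0$. Since $p_t\le1$ and $\lambda'>g-1$, the bounds (15) allow us to solve from time $-\infty$:

$$\bar v_t=\int_{-\infty}^te^{s-t}\exp\Big(gJ\int_s^tp_r\,dr\Big)gJb_s\,ds.$$

By Lemma 6, the right side lies in $L^2(\mu)$. Hence $b=0$, and so $\bar v=0$ and $\bar U=0$. Lemma 5 and (15) now give

$$1=\lim_n|v^n_0|=g\lim_n|U_0^n|\le \frac g{1+\lambda'}<1,$$

a contradiction. ∎

## 8. Proof of Theorem 2

Use integer times, with $(Kf)_t=f_{t-1}$ and $z^a_t=\sigma\xi^a_t$. Replace $D(t,s)$ by $2\cdot1_{t=s}$, and replace the free decay $e^{-t}$ by $1_{t=0}$. Programs now compute trajectories exactly.

Lemma 3 holds with $\gamma=\mathcal N(0,\sigma^2I)$, because $\pi_J$ is a mixture of translates of $\gamma$ by vectors of norm at most $3g$.

In Section 3, $P_n(t,s)$ equals $g^nd_{t-1}\otimes\dots\otimes d_s$ if $n=t-s$, and vanishes otherwise. The norm of $P$ is multiplicative, and the hypothesis of Lemma 7 bounds $\sum_s\|P(t,s)\|^2$. Lemma 7 follows, with a different smallness constant in (ii). The proofs of Lemmas 4–6 and Proposition 8 then apply as written, with induction in place of Gronwall's inequality.

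A mean-field solution now satisfies $S_{t+1}=\Psi(S_t)$, where $\Psi(s)=\sigma^2+g^2\mathbb E\phi(\sqrt sZ)^2$. The function $\Psi$ increases, and $\Psi(s)/s$ strictly decreases. So $\Psi$ has a unique fixed point $q$, which attracts $[\sigma^2,\sigma^2+g^2]$ uniformly. Since $S$ is defined for all times, $S_t=q$ for every $t$.

**Upper bound.** Follow Section 7 with $\lambda'>\lambda_\infty$. The weak limit satisfies $\bar v_{t+1}=gJ(p\bar v_t+b_t)$, where $p=\mathbb E\phi'(\sqrt qZ)$. By Jensen's inequality, $gp\le e^{\lambda_\infty}$. Solving from $-\infty$ and using Lemma 6 again gives $\bar v=\bar U=0$.

Thus $(x^n,v^n)\Rightarrow(Y,w)$, and $\mathbb Ew_{t+1}^2=g^2\mathbb E[\phi'(Y_t)^2w_t^2]$. Write $w_t$ as a multiple of $Y_t$ plus an independent Gaussian variable. Since $\phi'(y)^2$ decreases in $y^2$, the variables $\phi'(Y_t)^2$ and $Y_t^2$ are negatively correlated. Therefore

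$$\mathbb Ew_{t+1}^2\le e^{2\lambda_\infty}\mathbb Ew_t^2.$$

This is incompatible with $\mathbb Ew_0^2=1$ and $\mathbb Ew_t^2\le e^{2\lambda't}$ as $t\to-\infty$.

**Lower bound.** Add the condition $\|J^{-1}\|\le N^2$ to (G1). It holds with probability tending to one [19]. Suppose $\lambda_N\le\lambda'-\varepsilon$ along good matrices, where $\lambda'<\lambda_\infty$.

Put $\Theta_k=|\phi'(x_k)v_k|=|U_{k+1}|$. The increments of $\log\Theta_k$ have second moment $O(N)$. So Step 1 of Section 6 gives $\mathbb P(G_1)\ge c/N$. Fixing a dyadic range and rescaling, we select copies with $\Theta_1^a\ge1$ and $\Theta^a_k\le Ce^{\lambda'k}$ for $k\ge1$. They share $x_0$ and $v_1$.

Step 2 applies with $v_1$ in place of $v_0$ and $\bar A=\max_a\phi'(x_1^a)$. There are no jump times. We obtain (13), and hence

$$Q(t+1,t+1)\ge g^2V(t,t)Q(t,t),\qquad \liminf_a(\Theta_t^a)^2\ge V(t,t)Q(t,t).$$

Here $V(t,t)>0$, and $g^2V(t,t)\to e^{2\lambda_\infty}$ by Proposition 8. The bound on $\Theta_t^a$ therefore forces $Q=0$.

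The integration by parts in Step 3, with $\chi$ supported at a single time, now gives $v_t=0$ in the limit model for all $t\ge1$. From $v_1=0$ we see that $\bar U_2$ is sparse. From $w_2=0$ we get $|\bar U_2|=\lim_a\Theta_1^a\ge1$. Lemma 6 then shows that $\bar v_2=gJ\bar U_2$ is a nonzero function on $\Omega$. This contradicts $v_2=0$. ∎
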